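\documentclass{article}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\TW}{\mathrm{TW}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eqd}{\stackrel{\mathrm{(d)}}{=}}

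\title{Longest increasing subsequences for non-uniform densities,\\ and the directed landscape in a quadratic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L_n$ be the length of the longest increasing subsequence of $n$ i.i.d.\ points with a positive $C^2$ density $\rho$ on the unit square. Deuschel and Zeitouni proved in 1995 that $L_n\sim 2J\sqrt n$, where $J$ is the value of a variational problem. We find the next order. If the optimal curves are non-degenerate, then $(L_n-2J\sqrt n)/n^{1/6}$ converges in law and with all moments. Otherwise it tends to $+\infty$. The limit is built from passage times of the directed landscape in a quadratic potential, whose strength is given by $\partial_x\partial_y\log\rho$ along the optimal curves.

We compute the exact asymptotics of the Laplace transform of these passage times. It follows that, for an open and dense set of densities, the exponent $1/6$ of the Baik--Deift--Johansson theorem persists but the limit is not Tracy--Widom. We also determine the fluctuations for Luce permutations with regular non-increasing weights, including the Sukhatme weights.
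\end{abstract}

\medskip
\noindent{\bf Keywords:} Longest increasing subsequence, inhomogeneous Hammersley process, directed landscape, Luce permutations.

\section{Introduction}
\subsection{Model and main results}

A \emph{chain} is a finite subset of $\R^2$ whose points can be listed so that both coordinates increase strictly. We write $L(\mathcal P)$ for the largest size of a chain contained in $\mathcal P$. Let $\rho$ be a positive $C^2$ probability density on $[0,1]^2$, let $Z_1,Z_2,\dots$ be i.i.d.\ with density $\rho$, and put
$$
L_n=L(\{Z_1,\dots,Z_n\}).
$$
This is the length of the longest increasing subsequence of the ordinates, read from left to right.

If $\rho(x,y)=\rho_1(x)\rho_2(y)$, an increasing change of each coordinate makes the points uniform. The theorem of Baik, Deift and Johansson \cite{BDJ} then says that $(L_n-2\sqrt n)/n^{1/6}$ converges in law to a GUE Tracy--Widom variable $\TW$. There are two ways to escape this reduction. One is to allow atoms, as Basdevant, Gerin and Marivain \cite{BGM} do with a Hammersley process whose intensity depends on one coordinate. The other, which we take here, is to let the intensity depend jointly on both coordinates.

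A \emph{curve} is an absolutely continuous map $\gamma=(X,Y):[0,1]\to[0,1]^2$ from $(0,0)$ to $(1,1)$ with non-decreasing coordinates. Deuschel and Zeitouni \cite{DZ} proved that
\begin{equation}\label{eq:DZ}
\frac{L_n}{\sqrt n}\to 2J\ \text{ in probability},\qquad J=\sup_\gamma J(\gamma),\qquad J(\gamma)=\int_0^1\sqrt{\rho(\gamma(t))X'(t)Y'(t)}\,dt .
\end{equation}
Let $\Gamma$ be the set of maximizers. By Lemma \ref{lem:max} it is not empty, and its elements can and will be parametrized so that
\begin{equation}\label{eq:param}
\rho(\gamma(t))X'(t)Y'(t)=J^2 .
\end{equation}
The fluctuations of $L_n$ are governed by the functions
\begin{equation}\label{eq:K}
K_\gamma(t)=-2J^2\,\frac{\partial_x\partial_y\log\rho}{\rho}(\gamma(t)),\qquad \gamma\in\Gamma .
\end{equation}
Up to a constant factor, $K_\gamma$ is the curvature along $\gamma$ of the Lorentzian metric $\rho\,dx\,dy$. For a continuous $K:[0,1]\to\R$, define $\varphi_K$ and $D_K$ by
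$$
\varphi_K''+K\varphi_K=0,\qquad \varphi_K(0)=0,\quad\varphi_K'(0)=1,\qquad D_K=\varphi_K(1).
$$
We call $K$ \emph{stable} if $\varphi_K>0$ on $(0,1]$. For $\gamma\in\Gamma$, either $K_\gamma$ is stable and we call $\gamma$ \emph{non-degenerate}, or $D_{K_\gamma}=0$ and we call $\gamma$ \emph{degenerate} (Lemma \ref{lem:straight}).

Let $\cL(x,s;y,t)$ be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. The length of a continuous function $\pi:[0,1]\to\R$ is
$$
\ell(\pi)=\inf_{0=s_0<\dots<s_k=1}\ \sum_{i=1}^k\cL(\pi(s_{i-1}),s_{i-1};\pi(s_i),s_i),
$$
and similarly on other time intervals. We call $\pi$ a \emph{path} if $\pi(0)=\pi(1)=0$, and we set
\begin{equation}\label{eq:chi}
\chi_K=\sup_{\text{paths }\pi}\left\{\ell(\pi)+\int_0^1K(t)\pi(t)^2\,dt\right\}.
\end{equation}
For stable $K$, this supremum is a.s.\ finite and attained at a unique path $\pi_K$ (Proposition \ref{prop:chi}). Note that $\chi_0=\cL(0,0;0,1)\eqd\TW$.

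\begin{theorem}\label{th:main}
Let $\rho$ be a positive $C^2$ density on $[0,1]^2$, and put $N=J\sqrt n$.
\begin{enumerate}
\item {\bf (Non-degenerate case)} If every maximizer is non-degenerate, then $\Gamma$ is finite and
$$
\frac{L_n-2N}{N^{1/3}}\ \longrightarrow\ \max_{\gamma\in\Gamma}\chi_{K_\gamma}
$$
in law and with all moments, where the variables $\chi_{K_\gamma}$ are taken independent.
\item {\bf (Shape)} Suppose in addition that $\Gamma$ has a single element $\gamma=(X,Y)$. Apply $(X^{-1},Y^{-1})$ to any longest chain, interpolate linearly from $(0,0)$ to $(1,1)$, and write the result as $\{(t+2N^{-1/3}\pi^{(n)}(t),t):t\in[0,1]\}$. Then $\pi^{(n)}\to\pi_{K_\gamma}$ in law for the uniform norm.
\item {\bf (Degenerate case)} If some maximizer is degenerate, then $(L_n-2N)/N^{1/3}\to+\infty$ in probability.
\end{enumerate}
\end{theorem}

The next result shows that the limit laws do depend on $K$.

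\begin{theorem}\label{th:laplace}
For every stable $K$,
$$
\lim_{\lambda\to+\infty}\frac{\E[e^{\lambda\chi_K}]}{\E[e^{\lambda\TW}]}=\frac1{\sqrt{D_K}} .
$$
If $K,K'$ are stable and $\chi_K\eqd a\chi_{K'}+b$ with $a>0$, then $a=1$, $b=0$ and $D_K=D_{K'}$.
\end{theorem}

We say that $L_n$ \emph{has Tracy--Widom fluctuations} if $(L_n-b_n)/a_n\to\TW$ in law for some $a_n>0$ and $b_n\in\R$.

\begin{corollary}[The Tracy--Widom law is exceptional]\label{cor:generic}\
\begin{enumerate}
\item Among positive $C^2$ densities, those with a unique maximizer $\gamma$ and $D_{K_\gamma}\notin\{0,1\}$ form an open and dense set for the $C^2$ norm. For each of them $\mathrm{Var}(L_n)/n^{1/3}$ has a limit in $(0,\infty)$, and $L_n$ does not have Tracy--Widom fluctuations.
\item If $\partial_x\partial_y\log\rho\ge0$ on $[0,1]^2$, then the maximizer $\gamma$ is unique and non-degenerate. In this case $L_n$ has Tracy--Widom fluctuations if and only if $\partial_x\partial_y\log\rho$ vanishes identically on $\gamma$.
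\end{enumerate}
\end{corollary}

For example, take $\rho\propto e^{-\beta(x-y)^2}$ with $\beta>0$. The maximizer is the diagonal, $K\equiv-4\beta$, and $D_K=\sinh(2\sqrt\beta)/(2\sqrt\beta)$. Different values of $\beta$ give limit laws of different types.

\subsubsection*{The case of Luce permutations}

Draw i.i.d.\ letters from a distribution on $\{1,\dots,n\}$ with atoms proportional to $\theta_1,\dots,\theta_n$, and list the letters in order of first appearance. The result is a \emph{Luce permutation}. Its longest increasing subsequence has the same length, in law, as that of $(E_1,\dots,E_n)$, where the $E_k$ are independent exponential variables with rates $\theta_k$ (see \cite{CDK,BD}). We denote this length by $L_n^f$ when $\theta_k=f((k-1)/n)$.

Chatterjee, Diaconis and Kim \cite{CDK} asked for its asymptotics. Borga and Dubach \cite{BD} recently found the first order for a class of non-increasing $f$, and raised the question of the fluctuations. The relevant density is
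\begin{equation}\label{eq:luce}
\rho(x,y)=f(x)e^{-f(x)y},\qquad (x,y)\in[0,1)\times[0,\infty),
\end{equation}
and curves now run from $(0,0)$ to $(1,\infty)$.

\begin{theorem}\label{th:luce}
Let $f(x)=(1-x)^\alpha g(x)$ be non-increasing, where $\alpha\ge0$ and $g$ is positive and $C^2$ on $[0,1]$. For the density \eqref{eq:luce} we have $J<\infty$, the maximizer $\gamma$ is unique, and $-C(1-t)^{-2}\le K_\gamma(t)\le0$ for some $C$. The variable $\chi_{K_\gamma}$ defined by \eqref{eq:chi} is a.s.\ finite, and
$$
\frac{L_n^f-2J\sqrt n}{(J^2n)^{1/6}}\ \longrightarrow\ \chi_{K_\gamma}
$$
in law and with all moments. The fluctuations are Tracy--Widom if and only if $f$ is constant.
\end{theorem}

This covers the Sukhatme weights $\theta_k=n-k+1$, their positive powers, and the weights $\theta_k=e^{-\beta k/n}$ with $\beta\geq0$.

\subsection{Context and related results}

The work following \cite{DZ} has mostly concerned the first order. Sj\"ostrand \cite{Sjo} obtained the limit shape of the whole Young diagram, and Dubach \cite{Dub} studied unbounded densities. The Lorentzian reading of \eqref{eq:DZ} is developed in \cite{BBSSS}. To our knowledge, no limit law for $L_n$ has appeared in the literature for a smooth density with $K_\gamma\not\equiv0$, or for Luce permutations with a non-constant profile $f$.

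Tracy--Widom limits are known for inhomogeneous models whose parameters are attached to rows and columns, which remain determinantal \cite{GTW,BP}. They are also known for conjugation-invariant permutations with few cycles \cite{Kam}. We know of no determinantal formula for a general $\rho$. Confinement can change the limit law: in a strip much thinner than the transversal fluctuations it is Gaussian \cite{DJP}. In \eqref{eq:chi} the potential acts exactly on the scale of these fluctuations. In the physics literature, the KPZ equation in a quadratic potential is considered in \cite{BLR}.

We rely on two substantial results about the homogeneous model. One is the convergence of Poisson last passage percolation to $\cL$, due to Dauvergne and Vir\'ag \cite{DV}, who also proved Theorem \ref{th:main}(ii) for the uniform density. The other is Liu's theorem \cite{Liu} that the geodesic is Gaussian at a fixed time when its length is large (see \cite{GHZ} for the whole path).

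Several smaller ideas are also borrowed. The path extension in Lemma \ref{lem:maximal} is of the kind used in \cite{BSS,DV}. Identity \eqref{eq:shift} is the statistical tilt symmetry of \cite{SVBO}, and $D_K$ enters through the Gelfand--Yaglom formula \cite{GY}. Proposition \ref{prop:rigid} is related in spirit to the stability of geodesics under slight resampling \cite{GH}. A coupling between Luce permutations and i.i.d.\ samples was used at first order in \cite{BD}.

We leave two questions open: the speed of divergence in Theorem \ref{th:main}(iii), and whether $\chi_K$ can be Tracy--Widom for a sign-changing $K$ with $D_K=1$. The questions of \cite{BGM} about sequences with repeated letters are not treated here.

\subsection{Description of the paper and strategy of proof}

\begin{itemize}
\item In Section \ref{sec:var} we change coordinates so that a maximizer becomes the diagonal. At distance $N^{-1/3}$ from it, which is the scale explored by a longest chain, the intensity then varies by a factor $1+O(N^{-2/3})$. This changes the length by $O(N^{1/3})$, the size of the fluctuations.
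\item Section \ref{sec:chi} approximates $\chi_K$ by maxima of stationary fields minus quadratic forms.
\item Section \ref{sec:poisson} contains the main step. We couple homogeneous processes with intensities $N^2(1+aN^{-2/3})$ by thinning. A martingale-type argument shows that they converge to \emph{the same} directed landscape, up to the shift $a(t-s)$. We may therefore let $a$ depend on the position of the chain.
\item In Section \ref{sec:proof} we confine longest chains to the relevant windows and prove Theorem \ref{th:main}.
\item Section \ref{sec:laplace} proves Theorem \ref{th:laplace} and Corollary \ref{cor:generic}.
\item Section \ref{sec:luce} treats Luce permutations, for which $K$ may be unbounded.
\end{itemize}
The letters $c,C$ denote positive constants that may change from line to line.

\section{Preliminaries: the variational problem}\label{sec:var}

The facts in this section are classical in Lorentzian geometry. We give direct proofs.

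\begin{lemma}[Maximizers]\label{lem:max}\
\begin{enumerate}
\item If $J(\gamma_j)\to J$, then after reparametrization a subsequence of $(\gamma_j)$ converges uniformly to a maximizer.
\item Every maximizer admits the parametrization \eqref{eq:param}. Then $X,Y$ are $C^3$ diffeomorphisms and
\begin{equation}\label{eq:EL}
(1/X')'=\partial_x\log\rho(\gamma),\qquad (1/Y')'=\partial_y\log\rho(\gamma).
\end{equation}
The set $\Gamma$ is compact in $C^3$.
\item Distinct maximizers meet only at $(0,0)$ and $(1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Curves parametrized by $X+Y=2t$ form a compact set for the uniform norm. On this set $J(\gamma)$ is the infimum, over continuous $a>0$, of the continuous functionals $\frac12\int\sqrt{\rho(\gamma)}\,(aX'+Y'/a)$. It is therefore upper semicontinuous.

(ii) Take a maximizer with $X+Y=2t$. Replacing $X$ by $(1-\eps)X+\eps t$ gives a value at least $(1-C\eps)J+c\sqrt\eps\,\mathrm{Leb}\{X'=0\}$. So $X'>0$ a.e., likewise $Y'>0$ a.e., and we can impose \eqref{eq:param} a.e. Now replace $X'$ by $X'(1+\eps h)$, where $h$ is bounded and $\int hX'=0$. The derivative at $\eps=0$ is $\frac J2\int h\,(1+X'G)$, with $G(s)=\int_s^1\partial_x\log\rho(\gamma)$. It vanishes, so $1/X'+G$ is a.e.\ constant. The same argument applies to $Y$. Thus $X'$ and $Y'$ are bounded below, hence also above by \eqref{eq:param}. This gives \eqref{eq:EL} and the regularity.

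By \eqref{eq:EL}, $(\log X')'=-X'\partial_x\log\rho(\gamma)$. Since $X'$ takes the value $1$, we get $|\log X'|\le\|\partial_x\log\rho\|_\infty$, and similarly for $Y$. So $\Gamma$ is bounded in $C^2$, compact in $C^1$, and by \eqref{eq:EL} compact in $C^3$.

(iii) If two maximizers meet at an interior point, switching from one to the other there gives a maximizer, which is smooth. They are therefore tangent, and they coincide by uniqueness for \eqref{eq:EL}.
\end{proof}

Fix $\gamma=(X,Y)\in\Gamma$ and $K=K_\gamma$. The map $(X^{-1},Y^{-1})$ preserves chains and sends $\gamma$ to the diagonal. It turns $\rho$ into $J^2r$, where
\begin{equation}\label{eq:r}
r(x,y)=J^{-2}\rho(X(x),Y(y))X'(x)Y'(y).
\end{equation}
We call this operation \emph{straightening} along $\gamma$.

For $h\in H_0^1([0,1])$ put $Q_K(h)=\int_0^1(h'^2-Kh^2)$. By Sturm--Liouville theory, $K$ is stable if and only if $Q_K(h)\ge c\int h'^2$ for some $c>0$ and all $h$. If $Q_K\ge0$ and $K$ is not stable, then $\varphi_K>0$ on $(0,1)$, $D_K=0$ and $Q_K(\varphi_K)=0$. Also, $Q_K\ge0$ implies that $K-\eps$ is stable for every $\eps>0$.

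\begin{lemma}[Straightening]\label{lem:straight}\
\begin{enumerate}
\item As $u\to0$, uniformly in $t$,
\begin{equation}\label{eq:normal}
r(t+u,t)=1+\tfrac14K(t)u^2+o(u^2).
\end{equation}
\item We have $Q_K\ge0$. If all maximizers are non-degenerate, then $\Gamma$ is finite.
\item If $\partial_x\partial_y\log\rho\ge0$, then $r\le1$, $K\leq 0$ and $\Gamma=\{\gamma\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equations \eqref{eq:param} and \eqref{eq:EL} say that $\log r$ and $\partial_x\log r$ vanish on the diagonal. Hence
\begin{equation}\label{eq:triangle}
\log r(x,y)=-\int_y^x\!\!\int_y^u\partial_x\partial_y\log r(u,v)\,dv\,du .
\end{equation}
Since $\partial_x\partial_y\log r(t,t)=-K(t)/2$, this gives (i). It also gives $r\le1$ in (iii). Uniqueness follows because $\int\sqrt{X'Y'}<1$ for every curve other than the diagonal.

If $h$ is $C^1$, vanishes at $0$ and $1$, and $\|h'\|_\infty\to0$, then by (i)
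\begin{equation}\label{eq:second}
\int_0^1\sqrt{r(t+h(t),t)\,(1+h'(t))}\,dt=1-\tfrac18Q_K(h)+o\Big(\int h'^2\Big).
\end{equation}
So $Q_K\ge0$, and a non-degenerate maximizer is isolated in the compact set $\Gamma$.
\end{proof}

\section{Basic properties of $\chi_K$}\label{sec:chi}

We use the following facts from \cite{DOV} (Definition 10.1, Lemma 10.2, Corollary 10.7, Lemma 13.2 and Theorem 1.7). The bounds in (L3) and (L4) are weakened forms of those proved there.
\begin{enumerate}[label=(L\arabic*)]
\item $\cL$ is continuous on $\{s<t\}$, and $\cL(x,s;y,t)=\max_z\{\cL(x,s;z,u)+\cL(z,u;y,t)\}$ for $s<u<t$. Its restrictions to non-overlapping time intervals are independent.
\item For fixed $s<t$, the field $(x,y)\mapsto\cL(x,s;y,t)+(y-x)^2/(t-s)$ is stationary under all translations of $\R^2$. For $b>0$, the field $b^{-1/3}\cL(b^{2/3}x,bs;b^{2/3}y,bt)$ has the law of $\cL$.
\item There is a random $\fC$ with $\E[e^{c\fC^{3/2}}]<\infty$ such that, for all $x,y$ and $0\le s<t\le1$,
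$$
\left|\cL(x,s;y,t)+\frac{(y-x)^2}{t-s}\right|\le\fC\,(t-s)^{1/4}(1+|x|+|y|)^{1/4}.
$$
\item Almost surely, any two points $(x,s),(y,t)$ with $s<t$ are joined by a geodesic, that is, a continuous function of length $\cL(x,s;y,t)$. The geodesic $\pi_0$ from $(0,0)$ to $(0,1)$ is a.s.\ unique, and $|\pi_0(t)|\le\fC'(1-t)^{3/5}$ with $\E[e^{c\fC'^3}]<\infty$.
\end{enumerate}

From now on $m$ is a power of $2$, $t_k=k/m$ and $I_k=[t_{k-1},t_k]$. For $\bx\in\R^{m-1}$, with the convention $x_0=x_m=0$, put
$$
S_m(\bx)=\sum_{k=1}^m\Big(\cL(x_{k-1},t_{k-1};x_k,t_k)+\tfrac1mK(t_k)x_k^2\Big),\qquad\chi_{K,m}=\sup_\bx S_m(\bx).
$$
We can write $S_m(\bx)=\xi(\bx)-\langle\bx,H_K\bx\rangle$, where $H_K$ is the symmetric matrix given by
$$
\langle\bx,H_K\bx\rangle=m\sum_k(x_k-x_{k-1})^2-\frac1m\sum_kK(t_k)x_k^2 .
$$
The field $\xi$ does not depend on $K$, and it is stationary on $\R^{m-1}$ by (L1) and (L2). Completing the square gives, for every positive definite $H$ and every $\bj\in\R^{m-1}$,
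\begin{equation}\label{eq:shift}
\max_\bx\{\xi(\bx)-\langle\bx,H\bx\rangle+\langle\bj,\bx\rangle\}\ \eqd\ \max_\bx\{\xi(\bx)-\langle\bx,H\bx\rangle\}+\tfrac14\langle\bj,H^{-1}\bj\rangle .
\end{equation}

For a path $\pi$ we define
$$
\omega_k=\max_{t\in I_k}|\pi(t)-\pi(t_{k-1})|,\qquad\cE_m(\pi)=m\sum_k\omega_k^2,\qquad U_m(\pi)=\frac1m\sum_k\max_{t\in I_k}K(t)\pi(t)^2 .
$$
By the Cauchy--Schwarz inequality, $\|\pi\|_\infty^2\le\cE_m(\pi)$.

\begin{lemma}\label{lem:coercive}
Let $K$ be stable. There are $c_0\in(0,\frac14)$ and $m_0$ such that $U_m(\pi)\le(1-4c_0)\cE_m(\pi)$ for all $m\ge m_0$ and all paths $\pi$. In particular $H_K\ge4c_0H_0$ for $m\geq m_0$.
\end{lemma}

\begin{proof}
Let $\bar\pi$ interpolate $\pi$ linearly between the times $t_k$, and write $\cE=\cE_m(\pi)$. Then $\int\bar\pi'^2\le\cE$, so $\int K\bar\pi^2\le(1-c)\cE$ for some $c\in(0,1)$. For $t,t'\in I_k$ we have $|\pi(t)-\bar\pi(t')|\le2\sqrt{\cE/m}$, and therefore
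$$
K(t)\pi(t)^2\le K(t')\bar\pi(t')^2+\big(4\|K\|_\infty m^{-1/2}+|K(t)-K(t')|\big)\cE .
$$
Maximize over $t$, integrate over $t'$, sum over $k$ and take $m$ large. The last assertion follows from the case $\pi=\bar\pi$.
\end{proof}

\begin{proposition}\label{prop:chi}
Let $K$ be stable.
\begin{enumerate}
\item $\E[\sup_{m\ge m_0}e^{\lambda\chi_{K,m}}]<\infty$ for every $\lambda>0$.
\item Almost surely $\chi_K$ is finite, $\chi_{K,m}\to\chi_K$, and the maximizers of $S_m$ are bounded in the supremum norm, uniformly in $m\ge m_0$.
\item Almost surely \eqref{eq:chi} has a unique maximizer $\pi_K$. Moreover, if $S_m(\bx^m)\to\chi_K$ along a sequence $m\to\infty$, then $\max_k|x^m_k-\pi_K(t_k)|\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Joining the points $(x_k,t_k)$ by geodesics shows that
\begin{equation}\label{eq:chim}
\chi_{K,m}=\sup_\pi\Big\{\ell(\pi)+\frac1m\sum_kK(t_k)\pi(t_k)^2\Big\}.
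\end{equation}
Apply (L3) to the partition formed by the times $k/m_0$ and by times where the corresponding $\omega_k$ are attained. This gives $\ell(\pi)\le-\cE_{m_0}(\pi)+2m_0\fC(1+2\|\pi\|_\infty)^{1/4}$. For $m\ge m_0$, the potential terms in \eqref{eq:chi} and \eqref{eq:chim} are at most $U_{m_0}(\pi)$. Both functionals are therefore at most
$$
-4c_0\|\pi\|_\infty^2+2m_0\fC(1+2\|\pi\|_\infty)^{1/4}\le C(1+\fC^{8/7}).
$$
This proves (i), since $8/7<3/2$.

At $\pi_0$ the functionals are bounded below uniformly in $m$. So, for some random $B<\infty$, all paths whose value is within $1$ of the supremum lie in $\mathcal K=\{\|\pi\|_\infty\le B,\ \ell(\pi)\ge-B\}$. By (L3) applied to the partition $\{0,s,t,1\}$, the ratio $(\pi(t)-\pi(s))^2/(t-s)$ is bounded on $\mathcal K$. As $\ell$ is upper semicontinuous, $\mathcal K$ is compact. Hence the suprema are attained and the Riemann sums converge uniformly on $\mathcal K$. This proves (ii). It also reduces (iii) to uniqueness.

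Fix a dyadic $t$, and let $\chi_{K,m}(\theta)$ be \eqref{eq:chim} with the extra term $\theta\pi(t)$. Put
$$
\Delta_m=\chi_{K,m}(\theta)+\chi_{K,m}(-\theta)-2\chi_{K,m}\ge0 .
$$
By \eqref{eq:shift} and $H_K\ge4c_0H_0$ we have $\E[\Delta_m]\le C\theta^2$ for large $m$. If $\pi,\tilde\pi$ both maximize \eqref{eq:chi}, then $\liminf_m\Delta_m\ge\theta(\pi(t)-\tilde\pi(t))$. By Fatou's lemma, the supremum of $\pi(t)-\tilde\pi(t)$ over such pairs has mean at most $C\theta$ for every $\theta>0$. It is therefore zero a.s.
\end{proof}

\section{Poissonization and coupling with homogeneous processes}\label{sec:poisson}

Let $N\to\infty$ along any sequence. Let $\Pi$ be a Poisson process on $[0,1]^2$ with intensity $N^2r_N$, where $r_N\ge0$ is bounded. We use the notation
$$
[x,t]=(t+2xN^{-1/3},\,t),\qquad V_N(x,t)=N^{2/3}\big(r_N([x,t])-1\big).
$$
A \emph{trajectory} is a path $\pi$ such that $t+2\pi(t)N^{-1/3}$ is strictly increasing in $t$. Its \emph{weight} is
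$$
w(\pi)=N^{-1/3}\big(\mathrm{card}\{t:[\pi(t),t]\in\Pi\}-2N\big).
$$
Let $W_{N,M}$ be the largest weight of a trajectory with $\|\pi\|_\infty\le M$. Without this restriction, the largest weight is a.s.\ $W_N=N^{-1/3}(L(\Pi)-2N)$.

We realize $\Pi$ as follows. Let $\Xi$ be a Poisson process of intensity $N^2$ on $\R^2\times\R_+$, and put
$$
\Pi=\{z\in[0,1]^2:(z,u)\in\Xi,\ u\le r_N(z)\},\qquad\Pi^a=\{z\in\R^2:(z,u)\in\Xi,\ u\le1+aN^{-2/3}\}.
$$
For $p\le q$ coordinatewise, write $(p,q]=(p_1,q_1]\times(p_2,q_2]$. For $p=[x,s]\le q=[y,t]$ set
$$
\cL_N^a(x,s;y,t)=N^{-1/3}\Big(L\big(\Pi^a\cap(p,q]\big)-2N(t-s)-2N^{2/3}(y-x)\Big),
$$
and set $\cL_N^a=-\infty$ if $p\not\le q$. Suppose that $0=s_0\le\dots\le s_k=1$ and that $V_N(\pi(t),t)\le a_i$ on $[s_{i-1},s_i]$. Then
\begin{equation}\label{eq:split}
w(\pi)\le\sum_i\cL_N^{a_i}(\pi(s_{i-1}),s_{i-1};\pi(s_i),s_i).
\end{equation}
We need two facts about the homogeneous model. Both are contained in \cite[Theorem 1.7]{DV}.
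\begin{enumerate}[label=(P\arabic*)]
\item There is a coupling in which $\cL_N^0\to\cL$ a.s., uniformly on compact subsets of $\{s<t\}$.
\item For a unit Poisson process in a rectangle of area $A^2\ge1$, we have $\P(|L-2A|\ge RA^{1/3})\le Ce^{-cR}$.
\end{enumerate}
We work in the coupling (P1), enlarged so as to carry $\Xi$. The section is devoted to the following result.

\begin{theorem}[Convergence in a window]\label{th:window}
Let $K$ be stable, and assume that $V_N(x,t)-K(t)x^2\to0$ uniformly for bounded $x$. Then, for every $\eps>0$,
$$
\lim_{M\to\infty}\limsup_{N\to\infty}\P(|W_{N,M}-\chi_K|>\eps)=0 .
$$
If $\pi^N$ are random trajectories such that $\|\pi^N\|_\infty$ is tight and $w(\pi^N)\to\chi_K$ in probability, then $\|\pi^N-\pi_K\|_\infty\to0$ in probability.
\end{theorem}

The assumption on $V_N$ holds when $r_N=r$ satisfies \eqref{eq:normal}.

\subsection{Preliminaries for the proof of Theorem \ref{th:window}: a maximal inequality}

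\begin{lemma}\label{lem:maximal}
Let $1\le M\le N^{1/3}/100$, $|v|\le M$, $|a|\le M^2$, $R\ge0$ and $\tau\in[0,1]$. Outside an event of probability at most $CM^2e^{-cR}$, with $c,C$ absolute,
\begin{equation}\label{eq:maximal}
\cL_N^a(x,s;y,t)\le-2v(y-x)+\frac{a+v^2}{1-vN^{-1/3}}\,(t-s)+R
\end{equation}
for all $|x|,|y|\le M$ and all $0\le s<t\le1$ such that $\tau\in\{s,t\}$.
\end{lemma}

\begin{proof}
By a translation and a point reflection, it is enough to treat $s=\tau=0$. Put $\mu=1-vN^{-1/3}$ and $\nu=1+aN^{-2/3}$. The map $(z_1,z_2)\mapsto(N\mu z_1,N\nu z_2/\mu)$ sends $\Pi^a$ to a unit Poisson process. Write $L(p,q)$ for the size of its longest chain in $(p,q]$. Since $\mu+\nu/\mu-2=N^{-2/3}(a+v^2)/\mu$, inequality \eqref{eq:maximal} reads
\begin{equation}\label{eq:perimeter}
L(p,q)\le|q-p|_1+RN^{1/3},
\end{equation}
where $p,q$ are the images of $[x,0],[y,t]$. They satisfy $p_2=0$, $q_2<2N$, $|p_1|<5MN^{2/3}$ and $|q_1-q_2|<5MN^{2/3}$.

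If \eqref{eq:perimeter} fails for a pair satisfying these constraints, it fails for a rational one. So it suffices to bound the failure probability uniformly over finite lists of pairs. Order such a list by increasing $q_2$, and condition on $(p,q)$ being the first pair that fails. This event depends only on the points at heights in $(0,q_2]$. Put
$$
p^-=(-N+iN^{2/3},-N),\qquad q^+=(3N+jN^{2/3},3N),
$$
where $i=\lfloor p_1N^{-2/3}\rfloor$ and $j=\lceil(q_1-q_2)N^{-2/3}\rceil$. Each of the rectangles $(p^-,p]$ and $(q,q^+]$ has height in $[N,3N]$, and its sides differ by at most $N^{2/3}$. Its half-perimeter thus exceeds $2\sqrt{\text{area}}$ by at most $N^{1/3}$. By (P2) and independence, with conditional probability at least $1/4$,
$$
L(p^-,q^+)\ge L(p^-,p)+L(p,q)+L(q,q^+)>|q^+-p^-|_1+(R-C)N^{1/3}.
$$
There are at most $CM^2$ possible values of $(i,j)$. For each of them, the inequality between the extreme terms has probability at most $Ce^{-cR}$. This follows from (P2), because a half-perimeter is at least $2\sqrt{\text{area}}$.
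\end{proof}

\begin{lemma}\label{lem:modulus}
Fix $A,B,M>0$ and $\delta\in(0,1)$. Let $F_{N,m}$ be the event that some trajectory has weight at least $-B$ with respect to $\Pi^A$, and satisfies $\max_k|\pi(t_k)|\le M$ and $\max_k\omega_k\ge\delta$. Then $\lim_m\limsup_N\P(F_{N,m})=0$.
\end{lemma}

\begin{proof}
Take $m$ large. Apply Lemma \ref{lem:maximal} with $\sqrt m$ in place of $M$, with $a=A$, $v\in\{0,\pm\sqrt m\}$, $R=m^{1/4}$ and $\tau\in\{t_0,\dots,t_m\}$. The total failure probability is at most $Cm^2e^{-cm^{1/4}}$.

For a trajectory as in the statement, choose $k$ and $u\in I_k$ with $|\pi(u)-\pi(t_{k-1})|=\delta$. Use $v=0$ on $[0,t_{k-1}]$ and on $[u,1]$, and $v=\pm\sqrt m$ on $[t_{k-1},u]$. Outside the failure event, the weight is at most $-2\delta\sqrt m+3m^{1/4}+3A+2$. This is less than $-B$ for large $m$.
\end{proof}

\subsection{Changing the intensity: rigidity}

\begin{lemma}\label{lem:rigid}
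Let $\cL,\cL'$ be two directed landscapes on the time interval $[0,1]$, defined on the same probability space. Assume that the restrictions of the pair $(\cL,\cL')$ to non-overlapping time intervals are independent. Assume also that $|\cL'-\cL|(x,s;y,t)\le b(t-s)$ everywhere, for a constant $b$. Then $\cL=\cL'$ a.s.
\end{lemma}

\begin{proof}
Fix $p=(x,s)$ and $q=(y,t)$, and put $\Delta=\cL'(p;q)-\cL(p;q)$. Cut $[s,t]$ into $m$ intervals $[s_{k-1},s_k]$ of length $\delta$. Let $F_0=\cL(p;q)$, $F_m=\cL'(p;q)$ and
$$
F_k=\max_z\{\cL'(p;z,s_k)+\cL(z,s_k;q)\},\qquad0<k<m .
$$
Each $F_k$ has the law of $\cL(p;q)$, so it is integrable. Let $\mathcal G_k$ be generated by both landscapes on $[s,s_{k-1}]$ and on $[s_k,t]$.

By (L1), $F_k$ and $F_{k-1}$ are given by the same maximum over the positions at times $s_{k-1}$ and $s_k$. The only difference is that the middle term is $\cL'(\cdot,s_{k-1};\cdot,s_k)$ in $F_k$ and $\cL(\cdot,s_{k-1};\cdot,s_k)$ in $F_{k-1}$. These two fields have the same law, are independent of $\mathcal G_k$, and differ by at most $b\delta$. Hence
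$$
\E[F_k-F_{k-1}\mid\mathcal G_k]=0,\qquad|F_k-F_{k-1}|\le b\delta .
$$
Since $\Delta=\sum_k(F_k-F_{k-1})$, we obtain
\begin{equation}\label{eq:orth}
\E[\Delta^2]=\sum_k\E\big[(\Delta-\E[\Delta\mid\mathcal G_k])(F_k-F_{k-1})\big]\le b\int_s^t\E\big|\Delta-\E[\Delta\mid\mathcal G_{k(u)}]\big|\,du,
\end{equation}
where $k(u)$ is the index of the interval containing $u$.

Fix $u\in(s,t)$, write $k=k(u)$, and let $m\to\infty$. By (L1) and (L3), the $\mathcal G_k$-measurable variable $\max_z\{\cL(p;z,s_{k-1})+\cL(z,s_k;q)\}$ tends a.s.\ to $\cL(p;q)$. The same holds for $\cL'$. So the bounded variable $\Delta$ is an a.s.\ limit of $\mathcal G_{k(u)}$-measurable variables, and after truncation also an $L^1$ limit. The integrand in \eqref{eq:orth} thus tends to $0$ and is bounded. Hence $\Delta=0$ a.s., and we conclude by continuity.
\end{proof}

\begin{proposition}\label{prop:rigid}
For every $a\in\R$, we have $\cL_N^a(x,s;y,t)\to\cL(x,s;y,t)+a(t-s)$ in probability, uniformly on compact subsets of $\{0\le s<t\le1\}$.
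\end{proposition}

\begin{proof}
The process $\Pi^a$ has intensity $N'^2$, where $N'=N+\frac a2N^{1/3}+O(N^{-1/3})$. Applying (P1) with $N'$ shows that $\cL_N^a-a(t-s)$ converges in law to a directed landscape, uniformly on compact sets. So every subsequence has a further subsequence along which $(\cL_N^0,\cL_N^a-a(t-s))$ converges in law to a pair $(\cL,\cL')$ of directed landscapes. This pair inherits the independence of $\Xi$ in disjoint horizontal strips.

Suppose that $a>0$. Then $\cL_N^a\ge\cL_N^0$. Given $\Pi^a$, the process $\Pi^0$ is obtained by deleting points independently, each with probability $(1+o(1))aN^{-2/3}$. For fixed endpoints, a longest chain of $\Pi^a$ has $(2+o_\P(1))N(t-s)$ points, so it loses $(2a(t-s)+o_\P(1))N^{1/3}$ of them. Hence
$$
0\le\cL_N^a-\cL_N^0\le2a(t-s)+o_\P(1).
$$
In the limit, $|\cL'-\cL|\le|a|(t-s)$. For $a<0$ the same bound follows by exchanging the two processes. Lemma \ref{lem:rigid} gives $\cL=\cL'$, which proves the claim.
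\end{proof}

\subsection{Proof of Theorem \ref{th:window}}

Fix $M>2$, $B>0$ and $\eps\in(0,1)$, and put $A=\|K\|_\infty M^2+2$. Choose $\delta\in(0,\eps)$ such that, for large $m$ and $N$,
\begin{equation}\label{eq:frozen}
|V_N(x',t)-K(t_k)x^2|\le\eps\qquad\text{whenever }|x|\le M,\ |x'-x|\le2\delta,\ t\in I_k .
\end{equation}
Let $G$ be the event that $F_{N,m}$ does not occur and that
$$
\big|\cL_N^a(x,t_{k-1};y,t_k)-\cL(x,t_{k-1};y,t_k)-a/m\big|\le\eps/m
$$
for all $k$, all $|x|,|y|\le M$ and all $a\in\eps\Z\cap[-A,A]$. By Lemma \ref{lem:modulus} and Proposition \ref{prop:rigid}, $\lim_m\liminf_N\P(G)=1$. We argue on $G$.

\medskip\noindent{\bf Upper bound.}
Let $\pi$ be a trajectory with $\|\pi\|_\infty\le M$ and $w(\pi)\ge-B$. Its points belong to $\Pi^A$, so $\max_k\omega_k<\delta$. Put $x_k=\pi(t_k)$, and choose $a_k\in\eps\Z$ with $a_k-K(t_k)x_k^2\in[\eps,2\eps]$. By \eqref{eq:frozen} and \eqref{eq:split},
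\begin{equation}\label{eq:upper}
w(\pi)\le\sum_k\cL_N^{a_k}(x_{k-1},t_{k-1};x_k,t_k)\le S_m(\bx)+3\eps .
\end{equation}

\noindent{\bf Lower bound.}
Let $\bx$ have rational coordinates, with $\max_k|x_k|\le M-2$ and $S_m(\bx)\ge-B+3\eps$. Choose $a_k\in\eps\Z$ with $K(t_k)x_k^2-a_k\in[\eps,2\eps]$. For each $k$ take a longest chain of $\Pi^{a_k}$ between $[x_{k-1},t_{k-1}]$ and $[x_k,t_k]$. Almost surely no point lies on the boundary of any of these countably many rectangles. So there is a trajectory $\pi$ through all these chains with $\pi(t_k)=x_k$.

Its weight with respect to $\Pi^A$ is at least $S_m(\bx)-3\eps\ge-B$, so $\max_k\omega_k<\delta$. By \eqref{eq:frozen}, $V_N(\pi(t),t)\ge a_k$ on $I_k$. The chosen chains therefore belong to $\Pi$, and $W_{N,M}\ge S_m(\bx)-3\eps$.

\medskip
By Proposition \ref{prop:chi}(ii), if $M$ and $B$ are large and then $m$ is large, the following holds with probability close to $1$: the function $S_m$ has a maximizer with $\max_k|x_k|<M-2$, and its maximum exceeds $-B+3\eps$ and is within $\eps$ of $\chi_K$. The two bounds then give $|W_{N,M}-\chi_K|\le4\eps$ on $G$. This is the first assertion.

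For the second, apply \eqref{eq:upper} to $\pi^N$. With probability close to $1$ we have $\max_k\omega_k<\eps$ and $S_m((\pi^N(t_k))_k)\ge\chi_K-4\eps$. Here $\eps$ can be taken arbitrarily small and then $m$ arbitrarily large, so Proposition \ref{prop:chi}(iii) applies. \qed

\begin{lemma}[Several windows]\label{lem:indep}
Let $\Pi^{(1)},\dots,\Pi^{(d)}$ be processes as in Theorem \ref{th:window}, with stable functions $K_1,\dots,K_d$, defined on one probability space. Suppose that for all $M,\sigma>0$ their restrictions to $\{[x,t]:|x|\le M,\ \sigma\le t\le1-\sigma\}$ are independent for large $N$. Then, as $N\to\infty$ and then $M\to\infty$, the vector $(W^{(i)}_{N,M})_i$ converges in law to independent variables $\chi_{K_i}$.
\end{lemma}

\begin{proof}
Consider first one process. Define $\tilde S$ like $S_m$, with $\cL_N^0$ in place of $\cL$ and with the extreme times $0,1$ replaced by $\sigma,1-\sigma$. Let $\tilde W$ be the supremum of $\tilde S$ over $\max_k|x_k|\le M$. Take successively the limits $N\to\infty$, $\sigma\to0$, $m\to\infty$, $M\to\infty$. By (P1), the continuity of $\cL$ and Proposition \ref{prop:chi}, $\tilde W\to\chi_K$. By Theorem \ref{th:window}, $\tilde W-W_{N,M}\to0$ in probability. This last statement concerns only the law of $\Xi$.

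Now $W_{N,M}$ depends only on the points of $\Pi$ with $|x|\le M$. For each $i$, build $\Xi^{(i)}$ from the points of $\Pi^{(i)}$ with $|x|\le M$, using fresh independent randomness for their marks and for all other points. The variables $\tilde W^{(i)}$ involve only heights in $[\sigma,1-\sigma]$, so they are independent for large $N$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Localization and tail bounds}

\begin{proposition}\label{prop:local}
Let $r_N=r$ satisfy \eqref{eq:normal} with $K$ stable. There are $\eta,c,C>0$ such that, for large $N$ and all $R\ge0$,
$$
\P\Big(w(\pi)>R-c_0\|\pi\|_\infty^2\ \text{ for some trajectory with }\|\pi\|_\infty\le\eta N^{1/3}\Big)\le Ce^{-cR}.
$$
\end{proposition}

\begin{proof}
Take $c_0$ and $m=m_0$ from Lemma \ref{lem:coercive}. Apply Lemma \ref{lem:maximal} with $M+R$ in place of $R$, for all powers of two $M\le N^{1/3}/100$, all integers $|v|\le M$ and $|a|\le M^2$, and all $\tau\in\{t_0,\dots,t_m\}$. The total failure probability is at most $\sum_MCM^5e^{-c(M+R)}\le Ce^{-cR}$. We argue outside this event.

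Let $\eta$ be so small that $V_N(x,t)\le(K(t)+c_0)x^2$ for $|x|\le\eta N^{1/3}$. Take a trajectory with $\|\pi\|_\infty\le\eta N^{1/3}$, so that $\cE=\cE_m(\pi)\le4m^2\eta^2N^{2/3}$. Let $u_k\in I_k$ attain $\omega_k$. Let $v_k$ be an integer nearest to $m(\pi(u_k)-\pi(t_{k-1}))$, and put $a_k=\lceil\max_{I_k}(K+c_0)\pi^2\rceil$. Then
$$
\frac1m\sum_ka_k\le(1-3c_0)\cE+1,\qquad|a_k|+v_k^2\le b^2(1+\cE),
$$
where $b\ge1$ depends only on $K$ and $m$. Let $M$ be the least power of two with $M\ge b\sqrt{1+\cE}$. If $\eta$ is small and $N$ is large, then $M\le N^{1/3}/100$ and $2MN^{-1/3}b^2\le c_0$.

Apply \eqref{eq:split} and \eqref{eq:maximal}, with parameters $(a_k,v_k)$ on $[t_{k-1},u_k]$ and $(a_k,0)$ on $[u_k,t_k]$. The interval $I_k$ contributes at most
$$
-2v_k\big(\pi(u_k)-\pi(t_{k-1})\big)+\frac{v_k^2+a_k+c_0(1+\cE)}m+2(M+R)\ \le\ -m\omega_k^2+\frac{1+a_k+c_0(1+\cE)}m+2(M+R).
$$
Summing over $k$ gives $w(\pi)\le-2c_0\cE+3+4mb\sqrt{1+\cE}+2mR\le-c_0\cE+C+2mR$. Since $\cE\ge\|\pi\|_\infty^2$, the claim follows after changing $R$.
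\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that $r_N(t+u,t)\ge1-\Lambda u^2$ throughout the square. Then for every $p\ge1$, the $L^p$ norm of the negative part of $W_N$ is bounded by a constant depending only on $\Lambda$ and $p$, for all $N>0$.
\end{lemma}

\begin{proof}
Let $C_1\le M\le N^{1/3}/C_1$, where $C_1$ is large in terms of $\Lambda$, and put $a=-4\Lambda M^2$. Then $V_N\ge a$ for $|x|\le M$. By (P2), with probability at least $1-Ce^{-cM}$, an optimal trajectory $\pi$ for $\Pi^a$ has $\Pi^a$-weight at least $a-a^2N^{-2/3}-M>a-M^2/2$.

Suppose that $|\pi(u)|=M$ for some $u$. Use Lemma \ref{lem:maximal}, with a constant multiple of $M$ as size parameter and $R=M$. Take $v=\pm M$ on $[0,u]$ and $v=0$ on $[u,1]$. Outside an event of probability $CM^2e^{-cM}$, the weight is at most $a-M^2+CM^3N^{-1/3}+2M\le a-M^2/2$. This is a contradiction.

So with probability at least $1-Ce^{-cM}$ we have $\|\pi\|_\infty<M$, the points of $\Pi^a$ on $\pi$ belong to $\Pi$, and $W_N\ge-(4\Lambda+1)M^2$. Since $W_N\ge-2N^{2/3}$ always, this proves the lemma.
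\end{proof}

For $\gamma=(X,Y)\in\Gamma$, the \emph{$\eta$-tube} of $\gamma$ is $\{(x,y):|X^{-1}(x)-Y^{-1}(y)|<2\eta\}$.

\begin{lemma}\label{lem:global}
Suppose that $\Gamma$ is finite, and fix $\eta>0$. Consider a Poisson process with intensity $n\rho$. With probability at least $1-Ce^{-c\sqrt n}$, every chain with more than $(2J-c)\sqrt n$ points lies in the $\eta$-tube of a single maximizer.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_d$ be the complements of the tubes. By Lemma \ref{lem:max}(i) there is $\delta>0$ such that every curve passing within distance $\delta$ of each $F_i$ has $J(\gamma)\le J-\delta$. Fix a square grid of mesh $\eps<\delta/2$.

A chain that lies in no tube contains a point of each $F_i$. Round these $d$ points down to the grid. The chain is covered by the $d+1$ rectangles between consecutive rounded points (including the two corners), together with $2d$ rows and columns of the grid. For a rectangle $\mathcal R$, let $J_{\mathcal R}$ be the value of the variational problem between its corners. The values of the covering rectangles add up to at most $J-\delta+2d\sqrt{\eps\|\rho\|_\infty}$, which is at most $J-\delta/2$ for small $\eps$.

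There are finitely many grid rectangles. By \eqref{eq:DZ} and Talagrand's concentration inequality for longest increasing subsequences \cite[Theorem 7.1.2]{Tal}, for each $\eps'>0$ the longest chain in $\mathcal R$ has at most $(2J_{\mathcal R}+\eps')\sqrt n$ points with probability at least $1-Ce^{-c\sqrt n}$. Take $\eps'$ small.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}: the non-degenerate case}\label{sec:nondeg}

By Lemma \ref{lem:straight}, $\Gamma=\{\gamma_1,\dots,\gamma_d\}$ is finite. Take a Poisson process with intensity $n\rho$, and let $\Pi^{(i)}$ be its straightening along $\gamma_i$. It has intensity $N^2r^{(i)}$, where $r^{(i)}$ satisfies \eqref{eq:normal} with $K=K_{\gamma_i}$. All these processes give the same $W_N$.

The negative part of $W_N$ is bounded in every $L^p$ by Lemma \ref{lem:lower}. So is the positive part, by Proposition \ref{prop:local} and Lemma \ref{lem:global}. (On the exceptional event of the latter, bound $L$ by the total number of points and use the Cauchy--Schwarz inequality.) By Proposition \ref{prop:local}, with probability at least $1-Ce^{-cM}$, all trajectories with $M<\|\pi\|_\infty\le\eta N^{1/3}$ have weight at most $M-c_0M^2$. Together with Lemma \ref{lem:global} and the tightness of $W_N$, this gives
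$$
\lim_{M\to\infty}\liminf_{N\to\infty}\P\Big(W_N=\max_iW^{(i)}_{N,M}\Big)=1 .
$$
By Lemma \ref{lem:max}(iii), the windows of Lemma \ref{lem:indep} come from disjoint parts of the square for large $N$. Hence $W_N$ converges to the maximum of independent variables $\chi_{K_{\gamma_i}}$, in law and with all moments.

To de-poissonize, let $P^-\le P^+$ be Poisson variables with means $n\mp n^{3/5}$, independent of the $Z_i$. With probability at least $1-Ce^{-cn^{1/5}}$ we have $P^-\le n\le P^+$, and so $L_{P^-}\le L_n\le L_{P^+}$. Since $\sqrt{n\pm n^{3/5}}=\sqrt n+o(n^{1/6})$, assertion (i) follows. The convergence of the means also gives $L_{P^+}-L_n=o_\P(N^{1/3})$.

If $d=1$, apply the coupling of Section \ref{sec:poisson} to the sample of size $P^+$. A longest chain of $Z_1,\dots,Z_n$ defines a trajectory whose weight tends to $\chi_{K_\gamma}$ in probability. Its supremum norm is tight by Lemma \ref{lem:global} and Proposition \ref{prop:local}. The second part of Theorem \ref{th:window} gives (ii). \qed

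\begin{remark}\label{rem:dominated}
The same proof gives $W_N\to\chi_K$ in law for any measurable $r$ with $0\le r\le1$ that satisfies \eqref{eq:normal} with $K$ continuous. Indeed $K\le0$ is stable and $\Pi\subset\Pi^0$, so Lemma \ref{lem:global} is needed only for the uniform density.
\end{remark}

\subsection{Proof of Theorem \ref{th:main}: the degenerate case}

Straighten along a degenerate maximizer, and put $\varphi=\varphi_K$. We construct many disjoint curves that are almost optimal. For small $a$, parametrize the curve $t\mapsto(t+a\varphi(t),t)$ as $\gamma_a=(X_a,Y_a)$, in such a way that $r(\gamma_a)X_a'Y_a'$ is a constant $J_a^2$. Since $Q_K(\varphi)=0$, formula \eqref{eq:second} gives $J_a=1+o(a^2)$. Moreover
$$
X_a=Y_a+a\varphi(Y_a),\qquad Y_a'=1+O(a),\qquad X_a'^2=J_a^2\,\frac{1+a\varphi'(Y_a)}{r(\gamma_a)} .
$$
Using \eqref{eq:normal}, we get, uniformly in $t$ as $(a,u)\to0$,
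\begin{align*}
\log X_a'(t+u)-\log X_a'(t)&=\tfrac12a\varphi''(t)u+o(a^2+u^2),\\
\log r(X_a(t+u),Y_a(t))-\log r(\gamma_a(t))&=\tfrac14K(t)\big(u^2+2a\varphi(t)u\big)+o(a^2+u^2).
\end{align*}
Put $r_a(x,y)=r(X_a(x),Y_a(y))X_a'(x)Y_a'(y)$. When we add the two lines, the terms in $au$ cancel, because $\varphi''+K\varphi=0$. Hence
$$
r_a(t+u,t)=1+\tfrac14K(t)u^2+o(a^2+u^2).
$$

Fix $d\ge1$, and let $a_i=iz_NN^{-1/3}$ for $1\le i\le d$, where $z_N\to\infty$. Let $\Pi^{(i)}$ be the image of $\Pi$ under $(X_{a_i}^{-1},Y_{a_i}^{-1})$, in which each point $(x,y)$ is then kept independently with probability $e^{-(x-y)^2/4}$. If $z_N$ grows slowly enough, each $\Pi^{(i)}$ satisfies the assumption of Theorem \ref{th:window} with the stable function $K-1$. Since $\varphi>0$ on $(0,1)$ and $z_N\to\infty$, the windows of Lemma \ref{lem:indep} come from disjoint regions for large $N$.

We have $W_N\ge\max_iW^{(i)}_{N,M}$. Therefore, for all $R$ and $d$,
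$$
\limsup_{N\to\infty}\P(W_N\le R)\le\P(\chi_{K-1}\le R)^d .
$$
By Theorem \ref{th:laplace}, whose proof does not use this section, $\chi_{K-1}$ is not bounded above. So $W_N\to+\infty$ in probability, and we de-poissonize as before. \qed

\section{Asymptotics of the Laplace transform of $\chi_K$}\label{sec:laplace}

We first replace $K(t)\,dt$ by a signed measure $\kappa$ carried by a dyadic grid. For $b\in(0,1]$, call $\kappa$ \emph{$b$-stable} if $\int h^2d\kappa\le(1-b)\int h'^2$ for all $h\in H_0^1$. On any grid that carries $\kappa$, write $\kappa(\bx)=\sum_k\kappa(\{t_k\})x_k^2$, and define $H_\kappa$ by $\langle\bx,H_\kappa\bx\rangle=\langle\bx,H_0\bx\rangle-\kappa(\bx)$. Then $b$-stability is equivalent to $H_\kappa\ge bH_0$. For such $\kappa$ and $\lambda>0$, put
$$
\chi(\kappa)=\max_\bx\{\xi(\bx)-\langle\bx,H_\kappa\bx\rangle\},\qquad\mathcal Z_\lambda(\kappa)=\E[e^{\lambda\chi(\kappa)}],\qquad d\P_{\lambda,\kappa}=\frac{e^{\lambda\chi(\kappa)}}{\mathcal Z_\lambda(\kappa)}\,d\P .
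$$
By (L1), $\chi(\kappa)$ does not depend on the grid. By (L3), $\mathcal Z_\lambda(\kappa)$ is finite. Recall that $H_0^{-1}$ has entries $t_k(1-t_l)$ for $k\le l$.

\subsection{A comparison that is uniform in $\lambda$}

Let $d(\kappa,\kappa')$ be the supremum of $\int g\,d(\kappa-\kappa')$ over all $g$ with $g(0)=0$ and $|g(t)-g(s)|\le|t-s|^{1/2}$.

\begin{lemma}\label{lem:compare}
Let $\kappa,\kappa'$ be $b$-stable, and let $\bx^*$ be a measurably chosen maximizer for $\chi(\kappa)$ on a grid that carries both. For all $\lambda>0$,
\begin{equation}\label{eq:subgauss}
\lambda\,\E_{\lambda,\kappa}[(x_k^*-x_l^*)^2]\le\frac{|t_k-t_l|}{2b},
\end{equation}
and $|\log\mathcal Z_\lambda(\kappa')-\log\mathcal Z_\lambda(\kappa)|\le d(\kappa,\kappa')/b$.
\end{lemma}

\begin{proof}
For $H=H_\kappa$, the left-hand side of \eqref{eq:shift} is at least $\chi(\kappa)+\langle\bj,\bx^*\rangle$. Hence
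$$
\E_{\lambda,\kappa}[e^{\lambda\langle\bj,\bx^*\rangle}]\le e^{\lambda\langle\bj,H_\kappa^{-1}\bj\rangle/4}.
$$
Average this over $\pm\theta\bj$ and let $\theta\to0$. We get $\lambda\E_{\lambda,\kappa}[\langle\bj,\bx^*\rangle^2]\le\langle\bj,H_0^{-1}\bj\rangle/(2b)$, which implies \eqref{eq:subgauss}.

Put $g(t_k)=\lambda\E_{\lambda,\kappa}[(x_k^*)^2]$. By \eqref{eq:subgauss} and the Cauchy--Schwarz inequality, $|g(t_k)-g(t_l)|\le|t_k-t_l|^{1/2}/b$. The function $g$ extends to $[0,1]$ with the same H\"older bound. Since $\chi(\kappa')\ge\chi(\kappa)+(\kappa'-\kappa)(\bx^*)$, Jensen's inequality gives
$$
\log\mathcal Z_\lambda(\kappa')-\log\mathcal Z_\lambda(\kappa)\ge\int g\,d(\kappa'-\kappa)\ge-d(\kappa,\kappa')/b .
$$
Now exchange $\kappa$ and $\kappa'$.
\end{proof}

\subsection{The limit $\lambda\to\infty$}

The density of $\TW$ at $s$ is $\exp(-(\frac43+o(1))s^{3/2})$ as $s\to+\infty$. Hence $\log\mathcal Z_\lambda(0)\sim\lambda^3/12$, and $\chi_0/\lambda^2\to1/4$ in probability under $\P_\lambda:=\P_{\lambda,0}$.

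Liu \cite[Theorem 1.1]{Liu} proved that, for fixed $t\in(0,1)$, the law of $2s^{1/4}\pi_0(t)$ given $\chi_0=s$ converges to $\mathcal N(0,t(1-t))$ as $s\to\infty$. Conditional laws given $\chi_0$ are the same under $\P$ and $\P_\lambda$. So
\begin{equation}\label{eq:liu}
\sqrt\lambda\,\pi_0(t)\to\mathcal N\big(0,\tfrac12t(1-t)\big)\quad\text{in law under }\P_\lambda,\text{ as }\lambda\to\infty .
\end{equation}

\begin{lemma}\label{lem:det}
If $\kappa$ is $b$-stable for some $b>0$, then $\mathcal Z_\lambda(\kappa)/\mathcal Z_\lambda(0)\to\sqrt{\det H_0/\det H_\kappa}$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
The grid is fixed, and all limits are taken under $\P_\lambda$. Let $\mathbf G$ be a Gaussian vector with density proportional to $e^{-\langle\bz,H_0\bz\rangle}$, and put $\bz^*=(\sqrt\lambda\,\pi_0(t_k))_k$. The function
$$
\Phi(\bz)=\lambda\big(\chi_0-\xi(\bz/\sqrt\lambda)\big)+\langle\bz,H_0\bz\rangle
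$$
is nonnegative and vanishes at $\bz^*$. Define $R(\bj)=\max_\bz\{\langle\bj,\bz-\bz^*\rangle-\Phi(\bz)\}$. This function is convex and nonnegative, and $R(0)=0$. By \eqref{eq:shift},
\begin{equation}\label{eq:exact}
\E_\lambda\big[e^{R(\bj)+\langle\bj,\bz^*\rangle}\big]=e^{\langle\bj,H_0^{-1}\bj\rangle/4}=\E\big[e^{\langle\bj,\mathbf G\rangle}\big].
\end{equation}

Suppose that $\bj$ is a multiple of a basis vector $\mathbf e_k$. By \eqref{eq:liu} and Fatou's lemma, $\liminf\E_\lambda[e^{\langle\bj,\bz^*\rangle}]\ge\E[e^{\langle\bj,\mathbf G\rangle}]$. Comparing with \eqref{eq:exact} gives $\E_\lambda[e^{\langle\bj,\bz^*\rangle}(e^{R(\bj)}-1)]\to0$. As $\bz^*$ is tight, $R(\bj)\to0$ in probability. By convexity this extends to every $\bj$. Since $2R(\bj)\le R(2\bj)$, the integrand on the left of \eqref{eq:exact} is bounded in $L^2$. So every limit law of $\bz^*$ has the Laplace transform of $\mathbf G$, and $\bz^*\to\mathbf G$ in law.

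Put $Y_p=\max_\bz\{p\kappa(\bz)-\Phi(\bz)\}$, so that $\E_\lambda[e^{Y_p}]=\mathcal Z_\lambda(p\kappa)/\mathcal Z_\lambda(0)$. Fix $p>1$ such that $p\kappa$ is $(b/2)$-stable. By Lemma \ref{lem:compare}, $\E_\lambda[e^{Y_p}]$ is bounded in $\lambda$. If $\hat\bz$ attains $Y_1$, then
$$
Y_p\ge pY_1+(p-1)\Phi(\hat\bz),\qquad\kappa(\bz^*)\le Y_1\le\kappa(\hat\bz).
$$
Thus $e^{Y_1}$ is bounded in $L^p$ and $\Phi(\hat\bz)$ is tight. For every $\theta>0$, the definition of $R$ gives
$$
\theta\max_k|\hat z_k-z_k^*|\le\Phi(\hat\bz)+\max_{k,\pm}R(\pm\theta\mathbf e_k).
$$
Hence $\hat\bz-\bz^*\to0$ in probability, and $Y_1\to\kappa(\mathbf G)$ in law. We conclude that $\E_\lambda[e^{Y_1}]\to\E[e^{\kappa(\mathbf G)}]=\sqrt{\det H_0/\det H_\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:laplace}]
Let $\kappa_m=\frac1m\sum_kK(t_k)\delta_{t_k}$. Then $\chi(\kappa_m)=\chi_{K,m}$ and $H_{\kappa_m}=H_K$. By Lemma \ref{lem:coercive}, $\kappa_m$ is $4c_0$-stable for $m\ge m_0$. Apply Lemma \ref{lem:compare} to $\kappa_m$ and $\kappa_{m'}$, and let $m'\to\infty$ using Proposition \ref{prop:chi}. We obtain
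$$
\sup_{\lambda>0}\big|\log\E[e^{\lambda\chi_K}]-\log\mathcal Z_\lambda(\kappa_m)\big|\le\frac{d(\kappa_m,K\,dt)}{4c_0}\ \xrightarrow[m\to\infty]{}\ 0 .
$$
By Lemma \ref{lem:det}, it remains to find the limit of $\det H_K/\det H_0$. Let $my_{k+1}$ be the leading principal minor of order $k$ of the tridiagonal matrix $H_K/m$, and put $y_0=0$ and $y_1=1/m$. Expanding along the last row gives
$$
y_{k+1}-2y_k+y_{k-1}=-m^{-2}K(t_k)\,y_k .
$$
This is the standard difference scheme for $\varphi_K$. Hence $\det H_K/\det H_0=y_m\to D_K$.

If $\chi_K\eqd a\chi_{K'}+b$, the growth rate $\lambda^3/12$ forces $a=1$. Then $e^{\lambda b}\to\sqrt{D_{K'}/D_K}$, so $b=0$ and $D_K=D_{K'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Suppose that the maximizer is unique and non-degenerate. By Theorem \ref{th:laplace}, $\chi_K$ is not constant, so Theorem \ref{th:main} gives the variance asymptotics. By convergence of types, Tracy--Widom fluctuations imply $D_K=1$.

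(i) For density, take any $\rho$ and $\gamma=(X,Y)\in\Gamma$. Multiply $\rho$ by $\exp(-\eps(X^{-1}(x)-Y^{-1}(y))^2)$ and normalize. Then $\gamma$ becomes the unique maximizer, and $K$ becomes $K-4\eps$. The map $\eps\mapsto D_{K-4\eps}$ is analytic and unbounded, so it avoids $\{0,1\}$ for all small $\eps>0$.

For openness, let $\rho$ belong to the set and let $\rho_j\to\rho$ in $C^2$. The bounds in the proof of Lemma \ref{lem:max} are uniform in $j$, so any maximizers $\gamma_j$ of $\rho_j$ converge to $\gamma$ in $C^3$. The straightened densities then converge in $C^2$. Thus $K_{\gamma_j}\to K_\gamma$ uniformly, and \eqref{eq:second} holds uniformly in $j$. For large $j$, the curve $\gamma_j$ is therefore the only maximizer in a $C^1$ neighbourhood of fixed size, hence the only maximizer. Also $D_{K_{\gamma_j}}\notin\{0,1\}$.

(ii) By Lemma \ref{lem:straight}(iii), the maximizer is unique and $K\le0$, so $K$ is stable. If $K\not\equiv0$, then $D_K=1-\int_0^1(1-t)K\varphi_K\,dt>1$. If $K\equiv0$, the limit is $\chi_0$.
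\end{proof}

\section{Case of Luce permutations: proof of Theorem \ref{th:luce}}\label{sec:luce}

In this section $\rho$ is given by \eqref{eq:luce}. Note that $\partial_x\partial_y\log\rho=-f'(x)\ge0$.

\subsection{The optimal curve}

\begin{lemma}\label{lem:lucecurve}
We have $J<\infty$, and there is a unique maximizer. In the parametrization \eqref{eq:param}, $X$ and $Y$ are $C^3$ diffeomorphisms from $[0,1)$ onto $[0,1)$ and $[0,\infty)$. For some $\Lambda$, the function $K=K_\gamma$ and the straightened density \eqref{eq:r} satisfy
\begin{equation}\label{eq:lucebounds}
-\frac\Lambda{(1-t)^2}\le K(t)\le0,\qquad1-\frac{\Lambda u^2}{(1-t)^2}\le r(t+u,t)\le1 .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Existence.} In the column $2^{-j-1}\le1-x\le2^{-j}$ we have $\rho\le Cf_je^{-cf_jy}$, where $f_j=2^{-\alpha j}$. By the Cauchy--Schwarz inequality, the part of a curve in this column and above height $y$ contributes at most $C2^{-j/2}e^{-cf_jy/2}$. Hence $J<\infty$, and the part to the right of $x$ contributes at most $C\sqrt{1-x}$. Moreover the contribution from outside a large compact set is uniformly small. After the change of variable $y\mapsto y/(1+y)$, the functional is thus a uniform limit of upper semicontinuous ones, and it has a maximizer.

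Lemma \ref{lem:max} applies in the rectangle below any interior point of this maximizer. So it is a $C^3$ solution of \eqref{eq:param} and \eqref{eq:EL} on $[0,1)$. It tends to a point $(x_*,y_*)$ with $x_*=1$ or $y_*=\infty$. We show that both hold. Let $(x,y)$ be a point of the curve close to its end.

If $x_*<1$, the rest of the curve contributes at most $C\sqrt{x_*-x}\,e^{-f(x_*)y/2}$. The segment from $(x_*,y)$ to $(\frac{1+x_*}2,y+1)$ contributes at least $ce^{-f(x_*)y/2}$, which contradicts optimality. If $y_*<\infty$, the rest contributes at most $\sqrt{f(x)(1-x)(y_*-y)}$. The segment from $(x,y)$ to $(\frac{1+x}2,y+1)$ contributes at least $c\sqrt{f(x)(1-x)}$, again a contradiction. So $X$ and $Y$ are onto. As in Lemma \ref{lem:straight}, we get $r\le1$ and uniqueness.

\medskip\noindent{\bf Bound on $K$.} Along the curve put
$$
h=-\frac{f'(X)}{f(X)},\qquad z=f(X)Y,\qquad q=\frac1{f(X)Y'},\qquad\psi=qhX' .
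$$
Equations \eqref{eq:param}, \eqref{eq:K} and \eqref{eq:EL} give $X'=J^2qe^z$ and $K=-2J^2he^z$, and then
$$
\psi=\tfrac12q^2|K|,\qquad q'=\psi-1,\qquad qz'=1-z\psi,\qquad(\log X')'=(1-z)hX',\qquad(\log Y')'=1/q .
$$

Suppose that $\alpha=0$. Then $(\log X')'\le-(\log f(X))'$, so $X'$ is bounded. Also $(1/Y')'=-f(X)$ and $1/Y'>0$, so $1/Y'\ge f(1)(1-t)$. Hence $|K|=2hX'/q\le C/(1-t)$.

Suppose that $\alpha>0$. For $t$ close to $1$, $h$ is of order $1/(1-X)$ and $h'\le Ah^2X'$ for a constant $A>0$. Since $\psi=J^2q^2he^z$,
$$
q(\log\psi)'\le-1+\psi\,(2+A-z).
$$
We claim that $z$ is bounded. If not, there is a time close to $1$ at which $z>2+A$ and $z'>0$, that is, $z\psi<1$. While these two inequalities hold, $z$ increases, $q(\log\psi)'\le-1$ and $q(\log z)'\le\frac12$, so $z\psi$ decreases. They therefore hold up to time $1$. But then $-(\log f(X))'=\psi/q\le-\psi'$, so $f(X)$ stays bounded away from $0$. This contradicts $X\to1$.

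Thus $|K|\le C/(1-X)$. The part of the curve after time $t$ contributes $J(1-t)\le C\sqrt{1-X(t)}$. This gives $|K|\le C(1-t)^{-2}$.

\medskip\noindent{\bf Bound on $r$.} We now have $q'\le Cq^2(1-t)^{-2}-1$. Suppose that $q\le c(1-t)$ at some time, with $c$ small. Then this inequality and $q'\le-\frac12$ persist, and $q$ vanishes before time $1$, which is impossible. Hence $0\le(\log Y')'\le C/(1-t)$. For $u,v$ within $(1-t)/2$ of $t$, it follows that
$$
\partial_x\partial_y\log r(u,v)=\tfrac12|K(u)|\,\frac{Y'(v)}{Y'(u)}\le\frac C{(1-t)^2}.
$$
By \eqref{eq:triangle}, the lower bound on $r(t+u,t)$ holds for $|u|\le(1-t)/2$. For other $u$ it is trivial once $\Lambda\ge4$.
\end{proof}

\subsection{Convergence for i.i.d.\ points}

Let $\Pi$ have intensity $N^2r$, and put $T_j=1-2^{-j}$. By \eqref{eq:lucebounds}, Lemma \ref{lem:lower} applies with the same $\Lambda$ to each square $[T_i,T_{i+1}]^2$, rescaled to the unit square. Summing over $i\ge j$ gives
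\begin{equation}\label{eq:corner}
\big\|\big(2N(1-T_j)-L(\Pi\cap[T_j,1]^2)\big)_+\big\|_p\le C_p\,2^{-j/3}N^{1/3}.
\end{equation}
The case $j=0$, together with $r\le1$ and (P2), shows that $W_N$ is bounded in every $L^p$. Let $W$ be a subsequential limit in law. We show that $W\eqd\chi_K$.

\medskip\noindent{\bf Upper bound.}
Let $\phi_j:[0,1]\to[0,1]$ be continuous, equal to $1$ on $[0,T_j]$ and to $0$ on $[T_{j+1},1]$. The function $r(x,y)^{\phi_j(y)}$ lies between $r$ and $1$, and it satisfies \eqref{eq:normal} with $\phi_jK$. By Remark \ref{rem:dominated}, $W$ is stochastically smaller than $\chi_{\phi_jK}$.

These variables decrease to a limit $\chi_\infty\ge\chi_K$, which is a.s.\ finite because it dominates $W$. Their maximizers have length at least $\chi_\infty$. So they lie in a compact set, by the proof of Proposition \ref{prop:chi} with $K=0$. A limit point $\pi$ satisfies $\ell(\pi)+\int\phi_iK\pi^2\ge\chi_\infty$ for every $i$. Hence $\chi_\infty=\chi_K$, the path $\pi$ attains this value, and $W$ is stochastically smaller than $\chi_K$.

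\medskip\noindent{\bf Lower bound.}
Let $\chi^{(j)}$ be defined as in \eqref{eq:chi} on the time interval $[0,T_j]$, with $\pi(0)=\pi(T_j)=0$. By Remark \ref{rem:dominated} and the scaling in (L2), $N^{-1/3}(L(\Pi\cap[0,T_j]^2)-2NT_j)\to\chi^{(j)}$ in law. In view of \eqref{eq:corner}, it suffices to prove that $\liminf_j\chi^{(j)}\ge\chi_K$ a.s.

Let $\pi$ be the maximizer found above. The definition of $\ell$ and the continuity of $\cL$ give $\limsup_{t\to1}\ell(\pi|_{[0,t]})\le\ell(\pi)$. On the other hand, $\ell$ is additive, so (L3) gives
$$
\ell(\pi|_{[0,t]})\ge\ell(\pi)-\cL(\pi(t),t;0,1)\ge\ell(\pi)+\frac{\pi(t)^2}{1-t}-o(1).
$$
Thus $\ell(\pi|_{[0,t]})\to\ell(\pi)$ and $\pi(t)^2=o(1-t)$.

Follow $\pi$ up to time $T_j$, and then a geodesic $g_j$ from $(\pi(T_j),T_j)$ to $(0,T_{j+1})$. By (L3), $\ell(g_j)\to0$. Applying (L3) on both sides of any point of $g_j$ then gives $2^j\|g_j\|_\infty^2\to0$. By \eqref{eq:lucebounds}, $\int_{T_j}^{T_{j+1}}|K|g_j^2\to0$. Hence $\chi^{(j+1)}\ge\chi_K-o(1)$.

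\medskip
We have shown that $W_N\to\chi_K$ in law and with all moments. The de-poissonization of Section \ref{sec:nondeg} transfers this to $n$ i.i.d.\ points with density $\rho$.

\subsection{From i.i.d.\ points to Luce permutations}

Sort the $n$ points by their abscissas $U_1<\dots<U_n$, which are uniform order statistics. Given these, the ordinates $E_k'$ are independent exponential variables with rates $\theta_k'=f(U_k)$. Put $l=(\log n)^2$ and $i=n-k+1$. Call an event \emph{overwhelming} if its probability is $1-O(n^{-A})$ for every $A$.

By Chernoff's bound, it is overwhelming that $|n(1-U_k)-i|\le\sqrt{il}$ for all $i\ge l^2$. For these indices we then have $|\theta_k'/\theta_k-1|\le C\sqrt{l/i}$. Condition on such $(U_k)$, and couple $E_k$ and $E_k'$ maximally, independently over $k$. Given $(E_k)$, the events $\{E_k\ne E_k'\}$ are independent. For $i\ge l^2$ their probabilities are
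$$
\Big(1-\frac{\theta_k'}{\theta_k}e^{-(\theta_k'-\theta_k)E_k}\Big)_+\le C\sqrt{l/i}\,(1+\theta_kE_k)\le Cl^{3/2}i^{-1/2},
$$
where the last inequality holds on the overwhelming event $\max_k\theta_kE_k\le l$.

Consider the indices $i\ge l^2$ in a block $2^j\le i<2^{j+1}$. Their rates are comparable, so the densities of the $E_k$ are at most $C$ times a common probability density. The block therefore contains an increasing subsequence of length $s$ with probability at most $(C2^j)^s/s!^2$. So it is overwhelming that, in every such block, increasing subsequences have length at most $C2^{j/2}$.

Fix a longest increasing subsequence of $(E_k)$. On the events above, the conditional mean number of its indices with $E_k\ne E_k'$ is at most $l^2+Cl^{3/2}\log n\le Cl^2$. By Chernoff's bound it is overwhelming that this number is at most $2Cl^2$. The same argument applies with $E$ and $E'$ exchanged. Thus $|L_n^f-L_n|\le C(\log n)^4$ is overwhelming. Both variables are at most $n$, so the convergence in law and of moments passes to $L_n^f$.

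\subsection{The limit is not Tracy--Widom}

If $f$ is constant, then $K\equiv0$ and the limit is $\TW$. Otherwise $\phi_jK\not\equiv0$ for some $j$. Since $\chi_K\le\chi_{\phi_jK}$, Theorem \ref{th:laplace} gives
\begin{equation}\label{eq:lessthanone}
\limsup_{\lambda\to\infty}\frac{\E[e^{\lambda\chi_K}]}{\mathcal Z_\lambda(0)}\le D_{\phi_jK}^{-1/2}<1 .
\end{equation}
For a lower bound, \eqref{eq:subgauss} and Fatou's lemma give $\lambda\E_\lambda[\pi_0(t)^2]\le(1-t)/2$ for all $t$. With $\fC'$ as in (L4), the Jensen and Cauchy--Schwarz inequalities give $\E_\lambda[\fC'^2]\le\log\E_\lambda[e^{\fC'^2}]\le C\lambda^3$ for large $\lambda$. Since $\chi_K\ge\chi_0+\int K\pi_0^2$, Jensen's inequality and \eqref{eq:lucebounds} yield
$$
\log\frac{\E[e^{\lambda\chi_K}]}{\mathcal Z_\lambda(0)}\ge-C\int_0^1\frac{\min\{s,\ \lambda^4s^{6/5}\}}{s^2}\,ds\ge-C\log\lambda .
$$
If $\chi_K\eqd a\TW+b$ with $a>0$, these two bounds force $a=1$ and then $b=0$. The ratio would then equal $1$, contradicting \eqref{eq:lessthanone}. By convergence of types, this completes the proof of Theorem \ref{th:luce}. \qed

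\end{document}
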